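\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
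\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\numberwithin{equation}{section}

\title{Companion points on eigenvarieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the weight part of the conjecture of Breuil and Hansen on companion points at generic points of the eigenvarieties of definite reductive groups of any type that are quasi-split at $p$. The only arithmetic input is a family of Galois representations satisfying the classical local-global compatibility. There is no Taylor--Wiles hypothesis, the Galois representation need not be de Rham, and its weights may be non-regular or non-integral.
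\end{abstract}
\maketitle

\section{Introduction}
An overconvergent $p$-adic eigenform $f$ of finite slope and weight $k\geq 2$ is sometimes equal to $\theta^{k-1}g$ for an overconvergent eigenform $g$ of weight $2-k$. The existence of such a \emph{companion form} is governed by the restriction at $p$ of the Galois representation of $f$, see \cite{BE,Ber}. Breuil \cite{Br} and Hansen \cite{Ha} conjectured that the same holds in any rank. The points of an eigenvariety over a Galois representation $\rho$ should be the parameters of the triangulations of $\rho$ at $p$, together with the characters obtained from them by raising the weight in the Bruhat order. As in \cite{Wu2}, the conjecture has two parts:
\begin{enumerate}[label=(\alph*)]
\item find all the weights that occur for a given refinement;
\item pass from one refinement to the others.
\end{enumerate}

For definite unitary groups split at $p$ and generic crystalline $\rho$, both parts are known under the Taylor--Wiles hypothesis. This is due to Breuil--Hellmann--Schraen \cite{BHS3} for regular weights and to Wu \cite{Wu1,Wu2} for non-regular weights. Their proofs identify a patched eigenvariety with a union of components of the trianguline variety and then use local models. On the local side, Qian \cite{Qi} has determined the companion points on the trianguline variety beyond the crystalline case, under regularity conditions, and Conti--Moakher--Quast \cite{CMQ} have studied the trianguline variety for reductive groups. In this paper we prove (a) for groups of any type, without a de Rham or regularity condition. It turns out that (a) does not depend on modularity lifting.

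Let $G$ be a quasi-split connected reductive group over $\Q_p$ with simply connected derived group, and let $T$ be the torus of a Borel subgroup. Let $\Pi$ be a space of $p$-adic automorphic forms on a definite group whose component at $p$ is $G$, and let $R$ be its Hecke algebra. The eigenvariety $Y$ parametrizes pairs $(y,\chi)$, where $y$ is a system of Hecke eigenvalues and $\chi$ is a character of $T(\Q_p)$. We suppose that $R$ carries a local Galois representation $r$, with values in the adjoint quotient of the $L$-group, which has the expected properties at classical points (Assumption \ref{ass:main}). Write $\chi'\uparrow\chi$ if $\chi'$ is strongly linked to $\chi$ (\S\ref{sec:notation}). Here is the main result.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $(y,\chi)\in Y$ and suppose that $\chi$ is generic (\S\ref{sec:tri}). There is a unique character $\chi_0$, differing from $\chi$ by an element of the root lattice, such that $r_y$ is trianguline of parameter $\chi_0$. For any $\chi'$ differing from $\chi$ by an element of the root lattice,
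\[(y,\chi')\in Y\quad\Longleftrightarrow\quad\chi_0\uparrow\chi'.\]
\end{theorem}

If the weight of $\chi$ is regular, we prove without any genericity that $(y,\chi)$ has a companion point $(y,\chi_0)$ such that $\chi_0\uparrow\chi$ and $r_y$ is trianguline of parameter $\chi_0$.

Assumption \ref{ass:main} is known for definite unitary groups over totally real fields $F^+\neq\Q$, at split and inert primes, as soon as the residual representation $\overline\rho$ is absolutely irreducible. At split primes we obtain (a) at every point whose parameter $\underline\delta$ has no algebraic ratio $\delta_{v,i}\delta_{v,j}^{-1}$, $i\neq j$ (Corollary \ref{cor:unitary}). This includes semistable and non-de Rham representations, and it requires nothing more of $p$, of the tame level or of the image of $\overline\rho$. At classical generic crystalline points we obtain both (a) and (b).

The proof takes place on $Y$ itself. The triangulations at classical points spread out over $Y$, and they degenerate along a closed subset $\partial$. We must show that the points of $\partial$ have a companion point of lower weight. The boundary of a semi-infinite orbit in the affine Grassmannian is a hyperplane section \cite{MV}, and this implies that $\partial$ has pure codimension one near a generic character. Having a given companion is a closed condition. We may therefore move to a very general point of $\partial$, where only one positive root $\alpha$ is integral. Suppose that this point has no companion. Then its generalized eigenforms are ``classical along $\alpha$'', and we show that the corresponding infinitesimal deformation of $r_y$ is ``de Rham along $\alpha$''. A computation in rank one then shows that the triangulation does not degenerate.

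The last step is a variant of the argument of Bergdall \cite{Ber} on the ramification of the eigencurve. That partial classicality implies a partial de Rham property is an idea of Ding \cite{Di} and Wu \cite{Wu1}, who use the density of classical points on partial eigenvarieties. Here $\alpha$ need not be simple, so there may be no classical points on the relevant subvariety of $Y$. We use instead that the eigenforms are killed by a primitive ideal of $U(\fg)$ which also arises from a simple root. This lets us approximate them by locally algebraic vectors of arbitrary slope (Proposition \ref{prop:approx}). The argument refines the density argument by which Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS} determine infinitesimal characters. Related results on ideals in affinoid enveloping algebras are in \cite{AW,St}.

\begin{remark}
We do not prove (b) at non-classical points, so our results do not contain the main theorem of \cite{Wu2}. Among the companion constituents in the locally analytic socle conjecture, the method gives the one attached to $\chi_0$ (Corollary \ref{cor:simple}), but not the others. For a general definite group, the existence of $r$ is a case of the global Langlands conjectures and remains an assumption.
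\end{remark}

\begin{remark}
The derived group is assumed to be simply connected only so that there are enough dominant weights in \S\ref{sec:approx}. The proof applies to any quasi-split $G$ if Assumption \ref{ass:main}(3) is imposed for the weights of a finite central cover with simply connected derived group.
\end{remark}

Sections \ref{sec:conn} and \ref{sec:approx} contain the two local ingredients, on formal connections and on locally analytic functions. In \S\ref{sec:eigen} we introduce the eigenvariety and prove the partial de Rham property. In \S\ref{sec:comp} we find the companion points and specialize to unitary groups.

\subsection{Notation}\label{sec:notation}
Let $G$ be as above. Let $B=TN$ be a Borel subgroup, $\overline N$ the opposite unipotent group and $\delta_B$ the modulus character. Let $K/\Q_p$ be a finite Galois extension that splits $T$, and let $L\supset K$ be a finite extension of $\Q_p$. We enlarge $L$ whenever convenient, so that the points under consideration are $L$-points. Lie algebras are taken over $L$. We write $\Phi\supset\Phi^+$ for the absolute roots and the positive ones, $\varrho$ for the half sum of $\Phi^+$, $W$ for the absolute Weyl group and $\ell$ for the semisimple rank. We write $V_\lambda$ for the algebraic representation of highest weight $\lambda$, and $M(\mu)$ and $L(\mu)$ for the Verma module and the simple module of highest weight $\mu\in\ft^*$.

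A root $\alpha$ is \emph{integral} for $h\in\ft^*$ if $\langle h,\alpha^\vee\rangle\in\Z$, and $h$ is \emph{regular} if $\langle h,\alpha^\vee\rangle\neq0$ for all $\alpha$. For a continuous character $\chi$ of $T(\Q_p)$, put $h(\chi)=d\chi+\varrho$. If $\alpha\in\Phi^+$ and $k=\langle h(\chi),\alpha^\vee\rangle$ is a positive integer, put $s_\alpha\cdot\chi=\chi\alpha^{-k}$. The partial order $\uparrow$ is generated by the relations $s_\alpha\cdot\chi\uparrow\chi$.

Let $H$ be the adjoint quotient of the dual group of $G$, with Lie algebra $\fh$ and Borel subgroup $T_HN_H$, and let ${}^LH=H\rtimes\Gal(K/\Q_p)$. The character group of $T_H$ is $\Z\Phi^\vee$, and we use the same letter for an element of $\ft^*$ and its image in $\ft_H$. For dominant $\gamma\in\Z\Phi^\vee$, let $V^\gamma$ be the irreducible representation of $H$ with highest weight vector $e^\gamma$. Fix a finite set $\Delta$ of generators of the monoid of dominant $\gamma$. The \emph{Pl\"ucker relations} are the multihomogeneous equations of the flag variety of $H$ in $\prod_{\gamma\in\Delta}\mathbb{P}(V^\gamma)$.

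We follow \cite{KPX} for $(\varphi,\Gamma_K)$-modules, and write $\cR(\delta)$ for the rank one module attached to a character $\delta$ of $K^\times$. The cyclotomic character $\epsilon$ has Hodge--Tate weight one. A character of $K^\times$ is \emph{algebraic} if it is a product of integral powers of embeddings $K\to L$.

\section{Flagged connections}\label{sec:conn}
In this section $A$ is a complete Noetherian local domain over $L$ with residue field $L$. A bar denotes reduction modulo $\fm_A$.

\begin{definition}\label{def:flag}
A \emph{flagged connection} of weight $h\in\ft^*\otimes A$ consists of an operator $\nabla=t\partial_t+X$ with $X\in\fh\otimes A[[t]]$, and of vectors $v_\gamma\in V^\gamma\otimes A[[t]]$ for $\gamma\in\Delta$, such that:
\begin{enumerate}
\item $\nabla v_\gamma=\langle h,\gamma\rangle v_\gamma$;
\item the $v_\gamma$ satisfy the Pl\"ucker relations;
\item each $v_\gamma$ is non-zero modulo $t$ and is non-zero modulo $\fm_A$.
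\end{enumerate}
Its \emph{degeneracy locus} $\partial\subset\Spec A$ is the set of points at which some $v_\gamma$ vanishes modulo $t$.
\end{definition}

At the generic point, the $v_\gamma \bmod t$ define a Borel subalgebra that contains $X(0)$, and $X(0)$ maps to $h$ in its Cartan quotient. Thus the invariant polynomials take the same values on $X(0)$ and on $h$.

\begin{lemma}\label{lem:purity}
For any flagged connection, the following hold.
\begin{enumerate}
\item The set $\partial$ is the zero set of a single non-zero element of $A$.
\item Suppose that $\partial\neq\emptyset$ and that at most one positive root is integral for $\overline h$. Then there is such a root $\alpha$, and $\langle\overline h,\alpha^\vee\rangle>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By condition (1), the ideal of $A[[t]]$ generated by the coordinates of $v_\gamma$ is stable under $t\partial_t$. It is closed, so it contains the homogeneous components of its elements. By condition (3), it contains a power of $t$. Hence each $v_\gamma$ spans a direct summand over $A((t))$, and these lines define an $A((t))$-point of the flag variety. The associated $T_H$-torsor is trivial, because the lines are free and $\Delta$ generates the character group. So there is $g\in H(A((t)))$ such that
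\[v_\gamma=c_\gamma\,g^{-1}e^\gamma,\qquad c_\gamma\in A((t))^\times=t^{\Z}A[[t]]^\times.\]
The element $g$ defines a morphism from $\Spec A$ to the affine Grassmannian of $H$. Let $S_\nu$ be the $N_H((t))$-orbit of $t^\nu$ in the affine Grassmannian. After multiplying $g$ on the left by some $t^\nu$, we may assume that the generic point maps to $S_0$. Then $c_\gamma\in A[[t]]^\times$ by condition (3). At a point that maps to $S_\nu$, the $t$-adic valuation of $v_\gamma$ is $-\langle\nu,\gamma\rangle$.

By \cite[Prop.~3.1]{MV}, the closure $\overline{S_0}$ is the union of the $S_\nu$ for $\nu\in-\Z_{\geq0}\Phi^+$, and $\overline{S_0}\setminus S_0$ is a hyperplane section of $\overline{S_0}$ in a projective embedding. The preimage of this hyperplane section is $\partial$. As $A$ is local, (1) follows.

In (2), the closed point maps to $S_\nu$ for some non-zero $\nu\in-\Z_{\geq0}\Phi^+$. The vectors $t^{\langle\nu,\gamma\rangle}\overline v_\gamma$ are non-zero modulo $t$ and have eigenvalues $\langle\overline h+\nu,\gamma\rangle$. So $\overline h+\nu$ has the same invariants as $\overline X(0)$, and $\overline h+\nu=w\overline h$ for some $w\in W$. Since $\nu\in\Z\Phi$, the element $w$ is a product of reflections in roots that are integral for $\overline h$ \cite[\S3.4]{Hu}. As $w\neq1$, we get $w=s_\alpha$ and $\nu=-\langle\overline h,\alpha^\vee\rangle\alpha$.
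\end{proof}

For $k\geq1$, let $\ff_k(\nabla)\subset A$ be the $\ell$-th Fitting ideal of the cokernel of $\nabla$ on $\fh\otimes A[t]/t^{k+1}$. It vanishes at a point if and only if this cokernel has dimension at least $\ell+1$ there. We call $\xi\in\ft^*$ \emph{general} if it is non-zero on all coroots and on all differences $\gamma-\mu$, where $\gamma\in\Delta$ and $\mu\neq\gamma$ is a weight of $V^\gamma$.

\begin{lemma}\label{lem:rankone}
Consider a flagged connection over $A=L[[u]]$ of weight $h=\overline h+\varepsilon\xi$, where $\xi$ is general and $0\neq\varepsilon\in uA$. Suppose that $\alpha$ is the only positive root integral for $\overline h$, and that $k=\langle\overline h,\alpha^\vee\rangle>0$. If $\ff_k(\nabla)\subset\varepsilon A$, then $\partial=\emptyset$.
\end{lemma}
\begin{proof}
The element $\overline h$ is regular, so after conjugation by $H(A)$ we may assume that $X(0)=h$. Let $E\in\fh$ be a root vector of weight $-\alpha^\vee$. For $m\geq1$, the operator $m+\mathrm{ad}(h)$ is invertible on every weight space of $\fh\otimes A$, except on $AE$ when $m=k$. By successive gauge transformations $\exp(t^mX_m)$ with $X_m\in\fh\otimes A$, we may therefore assume that
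\[\nabla=t\partial_t+h+c\,t^kE,\qquad c\in A.\]
The submodule $D_0=(\ft_H\otimes A)\oplus At^kE$ of $\fh\otimes A[t]/t^{k+1}$ is stable under $\nabla$, and $\nabla$ is invertible on the quotient. So the cokernel of $\nabla$ can be computed on $D_0$. This module has rank $\ell+1$, and
\[\nabla X'=c\langle X',\alpha^\vee\rangle t^kE\quad(X'\in\ft_H),\qquad\nabla(t^kE)=-\varepsilon\langle\xi,\alpha^\vee\rangle t^kE.\]
Hence $\ff_k(\nabla)=(c,\varepsilon)$. By hypothesis $c'=c/(\varepsilon\langle\xi,\alpha^\vee\rangle)$ lies in $A$, and the gauge transformation $\exp(c't^kE)$ reduces us to $\nabla=t\partial_t+h$.

If $v_\gamma$ has a non-zero component of weight $\mu$ and of degree $m$ in $t$, then
\[m+\langle\overline h,\mu-\gamma\rangle+\varepsilon\langle\xi,\mu-\gamma\rangle=0.\]
As $\xi$ is general, this forces $\mu=\gamma$ and $m=0$. Thus $v_\gamma\in Ae^\gamma$. Since $\overline v_\gamma\neq0$, we get $v_\gamma\in A^\times e^\gamma$.
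\end{proof}

\section{Approximation by locally algebraic functions}\label{sec:approx}
Put $U=U(\fg)$. Let $\mathcal{Z}$ be its centre and $U_{\leq m}$ its usual filtration. Let $U=\bigoplus_\eta U_\eta$ be the isotypic decomposition for the adjoint action, indexed by highest weights, with projectors $\pr_\eta$. Fix a Chevalley lattice $\fg_{\cO}\subset\fg$ over $\cO_L$. For $e\geq0$, let $\|\cdot\|_e$ be the norm on $U$ with unit ball $U(p^e\fg_{\cO})$, and let $\widehat U_e$ be the completion. This norm is multiplicative, because the reduction of its unit ball is an enveloping algebra and hence a domain. On $U_{\leq m}$ we have $\|\cdot\|_e\leq p^{em}\|\cdot\|_0$.

\begin{lemma}\label{lem:proj}
There is a constant $C$ such that $\|\pr_\eta a\|_0\leq C^{m+1}\|a\|_0$ for all $\eta$, all $m$ and all $a\in U_{\leq m}$.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_\ell$ be the simple coroots, viewed as functions on $\ft^*$. There is an integer $M=O(m+1)$ such that $|x_i(w(\eta'+\varrho))|\leq M$, for the real absolute value, for all $i$, all $w\in W$ and all $\eta'$ occurring in $U_{\leq m}$. We may assume that $\eta$ occurs in $U_{\leq m}$. Put
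\[P_0=\prod_{i=1}^{\ell}\ \prod_{\substack{-M\leq j\leq M\\ j\neq x_i(\eta+\varrho)}}\frac{x_i-j}{x_i(\eta+\varrho)-j},\qquad P=\sum_{w\in W}P_0\circ w.\]
Then $P(\eta+\varrho)=1$, and $P(\eta'+\varrho)=0$ for the other $\eta'$. So $\pr_\eta$ agrees on $U_{\leq m}$ with the adjoint action of the element $z\in\mathcal{Z}$ that corresponds to $P$ under the Harish-Chandra isomorphism. This operator has norm at most $\|z\|_0$.

The polynomial $((2M)!)^\ell P$ lies in $\Z_p[x_1,\dots,x_\ell]^W$ and has degree at most $2M\ell$. This graded ring is finitely generated. Hence $((2M)!)^\ell z$ is a polynomial of degree at most $2M\ell$, with coefficients in $\Z_p$, in finitely many fixed elements of $\mathcal{Z}$. The lemma follows since $|(2M)!|_p\geq p^{-2M}$.
\end{proof}

\begin{lemma}\label{lem:finite}
The closure of $U_\eta$ in $\widehat U_e$ equals $\sum_j\widehat{\mathcal{Z}}a_j$ for finitely many $a_j\in U_\eta$, where $\widehat{\mathcal{Z}}$ is the closure of $\mathcal{Z}$.
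\end{lemma}
\begin{proof}
By Kostant \cite{Ko}, the module of covariants $\Hom_{\fg}(V_\eta,\mathrm{Sym}\,\fg)$ has a finite homogeneous basis over the invariants, and the values of this basis at a regular element are linearly independent. Symmetrization gives a $\mathcal{Z}$-basis $\phi_1,\dots,\phi_s$ of $\Hom_{\fg}(V_\eta,U)$. Let $(b_i)$ be a basis of $V_\eta$. Then the elements $\phi_j(b_i)$ form a $\mathcal{Z}$-basis of $U_\eta$.

By passing to symbols, we see that the columns of the matrix $(\phi_j(b_i))_{i,j}$ are right linearly independent over $U$. So this matrix has a left inverse over the skew field of fractions of $U$. We write it as $d^{-1}Q$, where $0\neq d\in U$ and $Q$ is a matrix over $U$. If $\phi=\sum_j z_j\phi_j$ with $z_j\in\mathcal{Z}$, then $Q\cdot(\phi(b_i))_i=(dz_j)_j$. As the norm is multiplicative, we get $\|z_j\|_e\leq c\max_i\|\phi(b_i)\|_e$ for a constant $c$. Finally, the matrix units of $\mathrm{End}(V_\eta)$ act continuously on $U_\eta$, since they come from the adjoint action of $U$. It follows that the coordinate maps $U_\eta\to\mathcal{Z}$ are continuous, which proves the lemma.
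\end{proof}

Now fix a simple root $\alpha_0$ and an integer $k\geq1$. Let
\[\fa=\{\kappa\in\ft^*\mid\langle\kappa+\varrho,\alpha_0^\vee\rangle=k\},\]
and let $\Lambda\subset\fa$ be the set of dominant algebraic weights in $\fa$. For $\kappa\in\fa$, put $M_0(\kappa)=M(\kappa)/M(\kappa-k\alpha_0)$. The underlying space of $M_0(\kappa)$ is a quotient of $U(\overline\fn)$ that does not depend on $\kappa$. We fix a basis of it consisting of weight vectors. The matrix coefficients of an element of $U$ in this basis are polynomials in $\kappa$.

Let $K_0\subset G(\Q_p)$ be a compact open subgroup, acting on $\cC^{\la}(K_0,L)$ by right translation.

\begin{proposition}\label{prop:approx}
Let $\kappa\in\fa$, and let $f\in\cC^{\la}(K_0,L)$ be killed by $\Ann_UM_0(\kappa)$. Then $f$ lies in the closed subspace spanned by the products of a locally constant function and a matrix coefficient of some $V_\lambda$ with $\lambda\in\Lambda$.
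\end{proposition}
\begin{proof}
By the Hahn--Banach theorem, it is enough to show that a distribution $\mu$ which kills these products also kills $f$. The function $f$ lies in a Banach space of analytic vectors on which $\fg$ acts continuously. So we can choose $e$ such that $a\mapsto(af)(g)$ extends continuously to $\widehat U_e$ for every $g\in K_0$. We also take $e$ so large that $\kappa$ lies in the ball $\mathbb{B}\subset\fa$ of weights bounded by $1$ on $\ft\cap p^e\fg_{\cO}$.

Fix a Lie lattice $\fg_0$ in the Lie algebra of $G(\Q_p)$. Let $K'=\exp(p^{e'}\fg_0)$, with $e'$ large enough for $f$ to be analytic on the cosets of $K'$. For $g\in K_0$ put
\[a_m=\frac1{m!}\int_{p^{e'}\fg_0}X^m\,d\mu(g\exp X)\in U_{\leq m}.\]
The distribution $\mu$ is bounded on the monomials in the coordinates of $p^{e'}\fg_0$. Hence $\|a_m\|_0\leq c\,(C'p^{-e'})^m$, where $C'$ depends only on $\fg_0$ and $c$ does not depend on $m$. We take $e'$ such that $CC'p^{e-e'}<1$. By Lemma \ref{lem:proj}, the family $(\pr_\eta a_m)_{\eta,m}$ is then summable in $\widehat U_e$. Put $b_\eta=\sum_m\pr_\eta a_m$ and $b=\sum_\eta b_\eta$. Taylor's formula gives
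\[\mu(1_{gK'}\phi)=(b\phi)(g)\]
if $\phi=f$, or if $\phi$ is a matrix coefficient of an algebraic representation.

It follows that $b$ kills $V_\lambda$ for all $\lambda\in\Lambda$. The images of the $b_\eta$ in $\mathrm{End}(V_\lambda)$ lie in distinct isotypic components, so each $b_\eta$ kills $V_\lambda$. By Lemma \ref{lem:finite}, $b_\eta=\sum_jz_jc_j$ is a finite sum with $z_j\in\widehat{\mathcal{Z}}$ and $c_j\in U$. The Harish-Chandra projection is continuous, so $z_j$ defines a rigid analytic function $z_j(\kappa')$ on $\mathbb{B}$. Put
\[b_\eta(\kappa')=\sum_jz_j(\kappa')c_j\in U.\]
Each matrix coefficient of $b_\eta(\kappa')$ on $M_0(\kappa')$ is a rigid analytic function of $\kappa'\in\mathbb{B}$.

If $\lambda\in\Lambda$ is large enough on the simple coroots other than $\alpha_0^\vee$, then $M_0(\lambda)\to V_\lambda$ is bijective on any prescribed finite set of weight spaces. So our matrix coefficient vanishes at all such $\lambda$. Since the derived group of $G$ is simply connected, the algebraic weights in $\fa$ form an affine lattice of full rank, and these $\lambda$ are $p$-adically dense in it. Hence the matrix coefficient vanishes on $\mathbb{B}$, and $b_\eta(\kappa)\in\Ann_UM_0(\kappa)$.

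The centre acts on $f$ by the infinitesimal character of $M_0(\kappa)$. Therefore $(b_\eta f)(g)=(b_\eta(\kappa)f)(g)=0$. Summing over $\eta$ and over the cosets $gK'$, we get $\mu(f)=0$.
\end{proof}

\section{The eigenvariety}\label{sec:eigen}
\subsection{Triangulations}\label{sec:tri}
Let $A$ be an affinoid $L$-algebra, and let $r:\cG_{\Q_p}\to{}^LH(A)$ be a continuous homomorphism lifting the projection to $\Gal(K/\Q_p)$. For a representation $V$ of $H$, let $D(V)$ be the $(\varphi,\Gamma_K)$-module of $V\circ r|_{\cG_K}$ over the Robba ring. The module $D(\fh)$ descends to $\Q_p$.

For $n$ large and an embedding $\sigma:K(\mu_{p^n})\to L$, localization gives a finite projective $A[[t]]$-module $\bD_\sigma(V)$, which is the $\sigma$-component of $D^+_{\mathrm{dif},n}$ (see \cite{BC,KPX}). The Lie algebra of $\Gamma_K$ acts on it by an operator $\nabla$ over $t\partial_t$, and the reduction of $\nabla$ modulo $t$ is the Sen operator. This is an exact tensor functor compatible with base change. Over a completed local ring of $A$ it can be trivialized, and then $\nabla=t\partial_t+X$ as in \S\ref{sec:conn}.

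Suppose that $A=L$. A non-zero map $\cR(\delta)\to D(V)$ remains non-zero after applying $\bD_\sigma$. Its image is saturated if and only if it remains non-zero modulo $t$ for all $\sigma$.

A \emph{triangulation} of $r$ is a family of saturated rank one submodules $\cF_\gamma\subset D(V^\gamma)$, $\gamma\in\Delta$, which satisfy the Pl\"ucker relations and such that the corresponding Borel subalgebra of $D(\fh)$ descends to $\Q_p$. It gives a filtration of each $D(V)$ with graded pieces $\cR(\delta_\mu)$, where $\mu$ runs over the weights of $V$. Here $\mu\mapsto\delta_\mu$ is a homomorphism from $\Z\Phi^\vee$ to the characters of $K^\times$, called the \emph{parameter}, and $\cF_\gamma\simeq\cR(\delta_\gamma)$. We count triangulations over $\overline L$. A character $\chi$ of $T(\Q_p)$ defines the parameter
\[\chi_\mu=\big((\chi\delta_B^{-1})\circ\mathrm{Norm}_{K/\Q_p}\circ\mu\big)\cdot\epsilon^{\langle\varrho,\mu\rangle},\]
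whose weight at $\sigma\in\Gal(K/\Q_p)$ is $\langle\sigma^{-1}h(\chi),\mu\rangle$. For $\GL_n$ this is the normalization of \cite{BHS3,Wu2}.

A parameter $\delta$ is \emph{generic} if for every $w\neq1$ in $W$ there is $\mu$ such that $\delta_{w\mu}\delta_\mu^{-1}$ is not algebraic. We say that $\chi$ is generic if its parameter is. We write $\delta\sim\delta'$ if all the $\delta'_\mu\delta_\mu^{-1}$ are algebraic.

\begin{lemma}\label{lem:generic}
Suppose that $r$ has a triangulation with generic parameter $\delta$. Then no other triangulation has a parameter $\delta'\sim\delta$, and $r$ has finitely many triangulations.
\end{lemma}
\begin{proof}
Let $\cF'$ be any triangulation, with parameter $\delta'$. Let $w$ be its position relative to the given one at a generic point of the Robba ring. Then $\cF'_\gamma$ lies in the submodule of $D(V^\gamma)$ given by the weights $\geq w\gamma$, and its projection to $\cR(\delta_{w\gamma})$ is non-zero. So $\delta'\sim\delta\circ w$. If $\delta'\sim\delta$, then $w=1$ and the triangulations coincide. In general $\delta\circ w$ is again generic, so there is at most one triangulation for each $w$.
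\end{proof}

\subsection{The setting}
Let $\Pi$ be a unitary Banach representation of $G(\Q_p)$ over $L$. Let $R$ be a complete Noetherian local $\cO_L$-algebra with finite residue field. Suppose that $R$ acts $G(\Q_p)$-equivariantly on the unit ball of $\Pi$, and that the action on its compact dual is continuous. Put $\fX=\mathrm{Spf}(R)^{\mathrm{rig}}$. We call a pair $(y,\chi)$ \emph{classical} if $\chi$ occurs in the Jacquet module of the locally algebraic vectors of $\Pi[\fm_y]$. In this case $\chi=\lambda\chi_{\mathrm{sm}}$, with $\lambda$ dominant algebraic and $\chi_{\mathrm{sm}}$ smooth. From now on we assume the following.

\begin{assumption}\label{ass:main}
\leavevmode
\begin{enumerate}
\item For some compact open subgroup $K_0$, we have $\Pi|_{K_0}\simeq\cC(K_0,L)^{m}$ with $m$ finite.
\item We are given a continuous $r:\cG_{\Q_p}\to{}^LH(\cO(\fX))$ lifting the projection to $\Gal(K/\Q_p)$.
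\item For every dominant algebraic $\lambda$ and every open $K'\subset K_0$, the ring $R[1/p]$ acts semisimply on $\Hom_{K'}(V_\lambda,\Pi)$. For each $y$ occurring there, $r_y$ is de Rham with Hodge--Tate cocharacter $\lambda+\varrho$.
\item Let $(y,\chi)$ be classical, with $\chi$ generic, $\chi_{\mathrm{sm}}$ unramified and $\mathrm{Ind}_{T\overline N}^G(\chi_{\mathrm{sm}}\delta_B^{-1})$ irreducible. Then $r_y$ has a triangulation with parameter $\delta\sim\chi$.
\end{enumerate}
\end{assumption}

Condition (4) is what the compatibility of the crystalline Frobenius with the Satake parameter gives. Neither (3) nor (4) says anything about the position of the Hodge filtration.

By \cite[\S3.1]{BHS1}, the action of $R$ on $\Pi^{\an}$ extends to an action of $\cO(\fX)$ by continuous operators. The dual of the Jacquet module $J_B(\Pi^{\an})$ is a coherent sheaf $\cM$ on $\fX\times\widehat T$, where $\widehat T$ is the space of characters of $T(\Q_p)$. The \emph{eigenvariety} $Y$ is the scheme-theoretic support of $\cM$.

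We shrink $K_0$ so that it has an Iwahori decomposition $\overline N_0T_0N_0$. The monoid $T^+$ of elements $s\in T(\Q_p)$ with $sN_0s^{-1}\subset N_0$ acts on $(\Pi^{\an})^{N_0}$ by the Hecke operators
\[U_sf=[N_0:sN_0s^{-1}]^{-1}\sum_{n\in N_0/sN_0s^{-1}}nsf.\]
Let $S(\chi)$ be the subspace of $(\Pi^{\an})^{N_0}$ on which $T_0$ acts by $\chi$. For $x=(y,\chi)$, let $E(x)\subset S(\chi)$ be the generalized eigenspace for $R$ and $T^+$ with eigenvalues $y$ and $\chi$. We recall the following standard consequences of (1), see \cite[\S4.2]{Em1}, \cite{Bu} and \cite[\S3.3]{BHS1}.
\begin{enumerate}[label=(E\arabic*)]
\item The space $Y$ is equidimensional of dimension $\dim T$. Each irreducible component has Zariski open image in the space of characters of the maximal compact subgroup of $T(\Q_p)$.
\item For $x=(y,\chi)\in Y$, the completed stalk $\widehat\cM_x$ is finite free over the completed local ring $P$ of $\ft^*$ at $h(\chi)$, and $\widehat\cM_x/\fm_P\widehat\cM_x$ is dual to $E(x)$. If $x\notin Y$, then $E(x)=0$.
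\item For a suitable $s\in T^+$, the space $S(\chi)$ is an inductive limit of Banach subspaces on which $U_s$ is compact. The generalized eigenspaces of $U_s$ for non-zero eigenvalues are finite-dimensional.
\end{enumerate}
We call a point $(y,\chi)\in Y$ \emph{exact} if $r_y$ has a triangulation of parameter $\chi$.

\begin{lemma}\label{lem:dense}
The exact points that satisfy the conditions in Assumption \ref{ass:main}(4) are Zariski dense in $Y$.
\end{lemma}
\begin{proof}
This is the usual argument. The torsion subgroup of $T(\Q_p)$ lies in that of $T(K)\simeq(K^\times)^{\dim T}$, so each of its characters is the restriction of an algebraic one. By (E1), every irreducible component of $Y$ therefore has a point of algebraic weight. In a small neighbourhood of this point the slopes are constant, and the points whose weight $\lambda$ is algebraic and large on all simple coroots are Zariski dense. These points are classical by \cite[Thm.~4.4.5]{Em1}. The valuation of $\chi_{\mathrm{sm}}$ lies far inside a Weyl chamber, so $\chi$ is generic and the smooth principal series is irreducible.

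Put $h_\sigma=\sigma^{-1}h(\chi)$. By (3), the triangulation given by (4) has weight $w_\sigma h_\sigma$ at $\sigma$ for some $w_\sigma\in W$. Let $\gamma$ be regular and dominant. The slope inequality for the rank one submodule of the \'etale module $D(V^\gamma)$ reads
\[v_p(\chi_\gamma(p))\geq\sum_\sigma\langle h_\sigma-w_\sigma h_\sigma,\gamma\rangle.\]
The left side is constant, so all the $w_\sigma$ are trivial for large $\lambda$.
\end{proof}

\subsection{Theta operators}
Let $\alpha\in\Phi^+$, and suppose that $k=\langle h(\chi),\alpha^\vee\rangle$ is a positive integer. By Verma's theorem, there is a non-zero $\theta\in U(\overline\fn)$ of weight $-k\alpha$ that defines an embedding $M(d\chi-k\alpha)\subset M(d\chi)$. For unitary groups, the last assertion below is \cite[Thm.~5.5]{BHS2}.

\begin{proposition}\label{prop:theta}
The operator $\theta$ induces a surjection $E(y,\chi)\to E(y,s_\alpha\cdot\chi)$. In particular, if $\chi'\uparrow\chi$ and $(y,\chi')\in Y$, then $(y,\chi)\in Y$.
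\end{proposition}
\begin{proof}
For $n\in N(\Q_p)$, the elements $\Ad(n)\theta$ and $\theta$ have the same image in $M(d\chi)$. So they act in the same way on vectors of weight $d\chi$ killed by $\fn$. It follows that $\theta$ maps $S(\chi)$ to $S(s_\alpha\cdot\chi)$, and that $U_s\theta=\alpha(s)^{-k}\theta U_s$ for $s\in T^+$.

Restriction to $\overline N_0$ identifies both spaces with $\cC^{\la}(\overline N_0,L)^m$, and $\theta$ with an invariant differential operator. Its transpose is multiplication by a non-zero element of $U(\overline\fn)$ on the distribution algebra. It is injective, since the distribution algebra of a uniform subgroup is a domain, and its image is closed, since it is coadmissible \cite[\S\S3--4]{ST}. So $\theta:S(\chi)\to S(s_\alpha\cdot\chi)$ is surjective.

By (E3) and the Riesz decomposition, $\theta$ maps the generalized $\chi(s)$-eigenspace of $U_s$ onto the generalized $(s_\alpha\cdot\chi)(s)$-eigenspace. These spaces are finite-dimensional. We conclude by decomposing them under $R$ and $T^+$.
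\end{proof}

\subsection{A partial de Rham property}
For $y\in\fX$ and an embedding $\sigma$, let $\ff_k\subset\widehat\cO_{\fX,y}$ be the ideal $\ff_k(\nabla)$ attached to $\bD_\sigma(\fh)$.

\begin{proposition}\label{prop:deRham}
Let $x=(y,\chi)\in Y$. Suppose that $\alpha$ is the only positive root integral for $h(\chi)$, that $k=\langle h(\chi),\alpha^\vee\rangle>0$, and that $(y,s_\alpha\cdot\chi)\notin Y$. Then $\ff_k$ kills $E(x)$.
\end{proposition}
\begin{proof}
Put $\mu=d\chi$. The Verma module $M(\mu)$ has length two, and $\theta$ kills $E(x)$ by Proposition \ref{prop:theta}. So every non-zero vector of $E(x)$ generates a copy of $L(\mu)$.

Choose $w\in W$ such that $\alpha_0=w\alpha$ is simple, and define $\kappa$ by $\kappa+\varrho=w(\mu+\varrho)$. Neither $\mu+\varrho$ nor $\kappa+\varrho$ takes a negative integral value on a positive coroot. The annihilator of a simple highest weight module with this property is the unique maximal ideal of $U$ with the given infinitesimal character \cite[Kap.~5]{Ja}. Hence
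\[\Ann_UL(\mu)=\Ann_UL(\kappa)\supset\Ann_UM_0(\kappa).\]
Let $\Lambda$ be the set of weights attached to $\alpha_0$ and $k$ in \S\ref{sec:approx}. Since $\Pi^{\an}\simeq\cC^{\la}(K_0,L)^m$, Proposition \ref{prop:approx} shows that $E(x)$ lies in the closure of the span of the locally algebraic vectors with weights in $\Lambda$.

Let $\mathfrak{Z}\subset\fX$ be the reduced Zariski closed subspace on which the cokernel of $\nabla$ on $\bD_\sigma(\fh)/t^{k+1}$ has dimension at least $\ell+1$. Suppose that $y'$ occurs in $\Hom_{K'}(V_\lambda,\Pi)$ for some $\lambda\in\Lambda$. Then the adjoint representation of $r_{y'}$ is de Rham, and its Hodge--Tate weights include $-k$ and $\ell$ copies of $0$. So $\bD_\sigma(\fh)$ has at $y'$ a basis of eigenvectors of $\nabla$ with these weights among the eigenvalues, and $y'\in\mathfrak{Z}$.

By the semisimplicity in Assumption \ref{ass:main}(3), the ideal $I\subset\cO(\fX)$ of $\mathfrak{Z}$ kills all locally algebraic vectors with weights in $\Lambda$. By continuity, it kills $E(x)$. As $\fX$ is quasi-Stein, $I$ generates the ideal sheaf of $\mathfrak{Z}$. The Fitting ideal vanishes on the reduced space $\mathfrak{Z}$, so $\ff_k\subset I\widehat\cO_{\fX,y}$.
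\end{proof}

\section{Companion points on the eigenvariety}\label{sec:comp}
\subsection{The degeneracy locus}
Let $Z$ be the normalization of an irreducible component of $Y$. We write $(y_z,\chi_z)$ for the image in $Y$ of a point $z\in Z$. We first recall the construction of the global triangulation, following \cite[\S6.3]{KPX}.

Let $\gamma\in\Delta$. By finiteness, base change and Tate duality for the cohomology of $(\varphi,\Gamma_K)$-modules \cite[\S4.4]{KPX}, there is a coherent sheaf $\mathcal{Q}_\gamma$ on $Z$ such that
\[\Hom_{\varphi,\Gamma_K}(\cR(\chi_\gamma),D(V^\gamma))=\Hom(\mathcal{Q}_\gamma,\cO)\]
after any affinoid base change. At an exact point this space is non-zero. It is one-dimensional there unless, for some weight $\mu\neq\gamma$ of $V^\gamma$, the character $\chi_{\gamma-\mu}$ is algebraic with non-negative exponents. Such characters form a closed discrete subset of the space of characters of $K^\times$, so the exceptions lie in a nowhere dense Zariski closed subset of $Z$. By Lemma \ref{lem:dense}, $\mathcal{Q}_\gamma$ has generic rank one.

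Let $Z'$ be the reduced irreducible component of the fibre product of the $\mathbb{P}(\mathcal{Q}_\gamma)$ that dominates $Z$. Then $\pi:Z'\to Z$ is proper and birational. As $Z$ is normal, $\pi$ is an isomorphism outside a closed subset of codimension at least two. On $Z'$ there are line bundles $\mathcal{L}_\gamma$ and maps
\[v_\gamma:\cR(\chi_\gamma)\otimes\mathcal{L}_\gamma\to D(V^\gamma)\]
that are non-zero at every point. The Pl\"ucker relations, and the invariance of the resulting Borel subalgebra under the descent datum to $\Q_p$, are Zariski closed conditions on $Z'$. They hold at a dense set of exact points, so they hold everywhere.

Thus, at every point of $Z'$, the saturations of the images of the $v_\gamma$ form a triangulation with parameter $\delta\sim\chi$. A point of $Z'$ is determined by this triangulation and by its image in $Z$. Let $\partial\subset Z$ be the image of the locus where the image of some $v_\gamma$ is not saturated. It is Zariski closed and nowhere dense. Let $Z^\circ\subset Z\setminus\partial$ be the Zariski open subset over which $\pi$ is an isomorphism. All points of $Z^\circ$ are exact.

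Suppose that $\pi$ is an isomorphism near $z$, and put $A=\widehat\cO_{Z,z}$. For each $\sigma$, the module $\bD_\sigma(\cR(\chi_\gamma))$ over $A[[t]]$ has a basis on which $\nabla$ acts by $\langle\sigma^{-1}h(\chi),\gamma\rangle$. The images of these bases under the $v_\gamma$ form a flagged connection over $A$ of weight $\sigma^{-1}h(\chi)$. The preimage of $\partial$ in $\Spec A$ is the union over $\sigma$ of the degeneracy loci of these connections.

\begin{proposition}\label{prop:key}
Let $C$ be an irreducible component of $\partial$ of codimension one in $Z$. There are $\alpha\in\Phi^+$ and an integer $k\geq1$ such that $\langle h(\chi_z),\alpha^\vee\rangle=k$ and $(y_z,s_\alpha\cdot\chi_z)\in Y$ for all $z\in C$.
\end{proposition}
\begin{proof}
For each pair $(\alpha,k)$, these conditions define a Zariski closed subset $C_{\alpha,k}$ of $C$. By (E2), the points of $Z$ at which two positive roots are integral form a countable union of closed subsets of codimension at least two. An irreducible rigid space is not a countable union of nowhere dense closed subsets, by Baire's theorem applied to a polydisc in its smooth locus. So it suffices to prove the following: if $z\in C$, if $\pi$ is an isomorphism near $z$, and if at most one positive root is integral for $\overline h=h(\chi_z)$, then $z$ lies in some $C_{\alpha,k}$.

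Put $x=(y_z,\chi_z)$ and $A=\widehat\cO_{Z,z}$. For some $\sigma$, the flagged connection over $A$ has a non-empty degeneracy locus. Since $\sigma$ only permutes $\Phi^+$, we omit it from the notation. By Lemma \ref{lem:purity}(2), there is a positive root $\alpha$ integral for $\overline h$, and $k=\langle\overline h,\alpha^\vee\rangle>0$.

Suppose that $(y_z,s_\alpha\cdot\chi_z)\notin Y$. By Proposition \ref{prop:deRham} and (E2),
\[\ff_k\widehat\cM_x\subset\fm_P\widehat\cM_x.\]
The ring $\widehat\cO_{Y,x}$ acts faithfully on the finite free $P$-module $\widehat\cM_x$. By the Cayley--Hamilton theorem, each $F\in\ff_k$ therefore satisfies in $\widehat\cO_{Y,x}$ an equation
\begin{equation}\label{eq:integral}
F^d+a_1F^{d-1}+\dots+a_d=0,\qquad a_i\in\fm_P^i.
\end{equation}

The ring $A$ is a finite extension of $P$, so the image of the degeneracy locus in $\Spec P$ is a proper closed subset. Choose a general $\xi\in\ft^*$ such that the line through $\overline h$ with direction $\xi$ is not contained in this subset. Take a prime of $A$ over this line and normalize the quotient. We get a local homomorphism $A\to L[[u]]$ under which the weight becomes $\overline h+\varepsilon\xi$ with $\varepsilon\neq0$, and $\fm_P$ generates the ideal $(\varepsilon)$.

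The generic point of $\Spec L[[u]]$ avoids the degeneracy locus. So we obtain a flagged connection over $L[[u]]$, which degenerates at the closed point. But (\ref{eq:integral}) shows that $\ff_k$ maps into $(\varepsilon)$. This contradicts Lemma \ref{lem:rankone}.
\end{proof}

\subsection{The companion points}
We call $(y,\chi)\in Y$ \emph{minimal} if there is no $(y,\chi')\in Y$ with $\chi'\uparrow\chi$ and $\chi'\neq\chi$.

\begin{proposition}\label{prop:minimal}
Let $z\in Z$ map to a minimal point $(y,\chi)$. Suppose that $r_y$ has finitely many triangulations, or that $h(\chi)$ is regular. Then $z\in Z^\circ$. In particular, $(y,\chi)$ is exact.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:key}, no component of $\partial$ of codimension one passes through $z$.

Suppose first that $r_y$ has finitely many triangulations. Then $\pi^{-1}(z)$ is finite. So $\pi$ is finite over a neighbourhood of $z$, and it is an isomorphism there because $Z$ is normal. By Lemma \ref{lem:purity}(1) and Krull's principal ideal theorem, every component of $\partial$ through $z$ has codimension one. Hence $z\notin\partial$.

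Suppose next that $h(\chi)$ is regular. Take a small affinoid neighbourhood $\Omega$ of $z$ on which the weight is regular and in which $\Omega\setminus Z^\circ$ has codimension at least two. For each $\sigma$, the Sen operator has the same invariants as $\sigma^{-1}h$ on $\Omega\cap Z^\circ$, hence on $\Omega$. Being regular semisimple, it lies in a unique Borel subalgebra over $\Omega$ in whose Cartan quotient it maps to $\sigma^{-1}h$. Let $\mathcal{N}_{\gamma,\sigma}\subset\bD_\sigma(V^\gamma)/t$ be the corresponding line subbundles. We may assume that they are trivial.

Over $\Omega\cap Z^\circ$, the reduction of $v_\gamma$ modulo $t$ is an isomorphism from $\mathcal{L}_\gamma$ to $\mathcal{N}_{\gamma,\sigma}$. So $\mathcal{L}_\gamma$ is trivial there, and $v_\gamma$ becomes a section of the reflexive sheaf $\mathcal{H}om(\mathcal{Q}_\gamma,\cO)$. By normality, it extends to $\Omega$. For every $\sigma$, its reduction is a section of $\mathcal{N}_{\gamma,\sigma}$ with no zero in codimension one, hence with no zero. The extended maps thus have saturated images and give a section of $\pi$ over $\Omega$. So $\Omega\subset Z^\circ$.
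\end{proof}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:main}, let $(y,\chi)\in Y$.
\begin{enumerate}
\item Suppose that $r_y$ has finitely many triangulations, or that $h(\chi)$ is regular. Then there is $\chi_0\uparrow\chi$ such that $r_y$ has a triangulation of parameter $\chi_0$, and such that $(y,\chi')\in Y$ whenever $\chi_0\uparrow\chi'$.
\item Suppose that $\chi$ is generic. Then there is a unique $\chi_0\in\chi\cdot\Z\Phi$ such that $r_y$ has a triangulation of parameter $\chi_0$, and
\[\{\chi'\in\chi\cdot\Z\Phi\mid(y,\chi')\in Y\}=\{\chi'\mid\chi_0\uparrow\chi'\}.\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Only finitely many characters are strongly linked to $\chi$, so there is a minimal point $(y,\chi_0)$ with $\chi_0\uparrow\chi$. Its weight $h(\chi_0)$ is conjugate to $h(\chi)$ under $W$. The point is exact by Proposition \ref{prop:minimal}, and the last assertion follows from Proposition \ref{prop:theta}.

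(2) Since $\pi$ is surjective, $r_y$ has a triangulation with parameter $\delta\sim\chi$. By Lemma \ref{lem:generic}, it is the only one with this property, and $r_y$ has finitely many triangulations. So (1) gives the existence of $\chi_0$ and the inclusion $\supset$. An element of $\chi\cdot\Z\Phi$ is determined by the weights of its parameter, so $\chi_0$ is unique. If $(y,\chi')\in Y$ and $\chi'\in\chi\cdot\Z\Phi$, then (1) applied to $(y,\chi')$ and this uniqueness give $\chi_0\uparrow\chi'$.
\end{proof}

\begin{corollary}\label{cor:simple}
In Theorem \ref{thm:main}(2), every non-zero eigenvector $f\in E(y,\chi_0)$ generates the simple $\fg$-module $L(d\chi_0)$.
\end{corollary}
\begin{proof}
Otherwise $Uf$ contains a non-zero vector $af$ killed by $\fn$, where $a\in U(\overline\fn)$ has weight $-\nu\neq0$. By the theorem of Bernstein--Gelfand--Gelfand, $\chi_0\nu^{-1}\uparrow\chi_0$. The annihilator of $f$ in $U$ is stable under $\Ad(B)$, so it kills all the translates of $f$ by $B(\Q_p)$. The first computation in the proof of Proposition \ref{prop:theta} then shows that $af\in E(y,\chi_0\nu^{-1})$. This contradicts the minimality of $(y,\chi_0)$.
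\end{proof}

For $\GL_n$ and integral weights, the adjunction formula \cite[Thm.~4.3]{Br} translates this into a non-zero map from the companion constituent attached to $\chi_0$ to $\Pi[\fm_y]^{\an}$.

\subsection{Definite unitary groups}
Let $F$ be a totally imaginary quadratic extension of a totally real field $F^+\neq\Q$. Let $\mathbb{G}$ be a definite unitary group of rank $n$ over $F^+$ that splits over $F$. Suppose that the places of $F^+$ above $p$ are unramified in $F$ and that $\mathbb{G}$ is quasi-split at them. Put $G=(\mathrm{Res}_{F^+/\Q}\mathbb{G})_{\Q_p}$. Let $U^p$ be a tame level, and let $\overline\rho:\cG_F\to\GL_n(k_L)$ be modular and absolutely irreducible. Let $\Pi=\widehat S(U^p,L)_{\overline\rho}$ be the localized space of continuous functions on $\mathbb{G}(F^+)\backslash\mathbb{G}(\mathbf{A}_{F^+}^\infty)/U^p$, and let $R$ be its completed Hecke algebra. Then $Y$ is the usual eigenvariety $Y(U^p,\overline\rho)$.

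Let us check Assumption \ref{ass:main}. Condition (1) holds for any small pro-$p$ subgroup $K_0$. Since $\overline\rho$ is absolutely irreducible, there is a representation $\rho_R:\cG_F\to\GL_n(R)$, and $R$ is a quotient of a Galois deformation ring. There is an isomorphism $\rho_R^c\simeq\rho_R^\vee$ up to a power of $\epsilon$, unique up to a scalar. So the projectivization of $\rho_R$ extends to a homomorphism $\cG_{F^+}\to\mathrm{PGL}_n(R)\rtimes\Gal(F/F^+)$. By Shapiro's lemma, its restrictions at the places above $p$ give $r$. The Hecke algebra acts semisimply on classical forms. The remaining assertions in (3) and (4) follow from base change to $\GL_n$ \cite{La}, which is compatible at the archimedean and unramified places, and from the known Hodge--Tate weights and crystalline Frobenius eigenvalues of the associated Galois representations \cite{CH,Ca}. At an inert place, the triangulation given by the refinement descends because of the uniqueness in Lemma \ref{lem:generic}.

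Thus Theorem \ref{thm:main} holds for these groups with no further assumption. We make it explicit when every $v\mid p$ splits in $F$. As in \cite{Wu2}, write the points of $Y(U^p,\overline\rho)$ as $(\rho,\iota(\underline\delta))$, where
\[\iota(\underline\delta)=\delta_B\cdot(\delta_{v,1},\delta_{v,2}\epsilon,\dots,\delta_{v,n}\epsilon^{n-1})_{v\mid p}.\]

\begin{corollary}\label{cor:unitary}
Suppose that every $v\mid p$ splits in $F$. Let $(\rho,\iota(\underline\delta))\in Y(U^p,\overline\rho)$, and assume that $\delta_{v,i}\delta_{v,j}^{-1}$ is not algebraic for any $v$ and any $i\neq j$.
\begin{enumerate}
\item The $\rho_v$ have a unique tuple of triangulations whose parameter $\underline\delta^0$ differs from $\underline\delta$ by an algebraic character. If $\underline\delta'\underline\delta^{-1}$ is algebraic, then $(\rho,\iota(\underline\delta'))\in Y(U^p,\overline\rho)$ if and only if $\iota(\underline\delta^0)\uparrow\iota(\underline\delta')$.
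\item Suppose that $\rho$ comes from a classical automorphic form of tame level $U^p$, and is generic crystalline in the sense of \cite[\S5.2]{Wu2}. Then $(\rho,\chi)\in Y(U^p,\overline\rho)$ if and only if $\iota(\underline\delta^0)\uparrow\chi$ for the parameter $\underline\delta^0$ of some tuple of triangulations of the $\rho_v$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) A triangulation of $r_y$ is a tuple of triangulations of the $D_{\mathrm{rig}}(\rho_v)$. The existence of $\underline\delta^0$ is \cite[Thm.~6.3.13]{KPX}. The proof of Lemma \ref{lem:generic}, applied to $\GL_n$ over $F_v^+$, gives the uniqueness and shows that there are finitely many triangulations. As in the proof of Theorem \ref{thm:main}, it remains to show that at a minimal point $(\rho,\iota(\underline\delta'))$ the $\rho_v$ are trianguline of parameter $\underline\delta'$.

By Proposition \ref{prop:minimal}, such a point is the image of a point of some $Z^\circ$. Let $\iota(\underline\delta^Z)$ be the universal character over $Z^\circ$. The $D_{\mathrm{rig}}(\rho_v)$ have a family of triangulations over $Z^\circ$, whose graded pieces are given by characters $\delta''_{v,i}$ by \cite[Thm.~6.2.14]{KPX}. The ratios of the $\delta''_{v,i}$ agree with those of the $\delta^Z_{v,i}$ after composition with the norm from $K$. Both products over $i$ equal $\det\rho_v$. So $\delta''_{v,i}/\delta^Z_{v,i}$ has bounded finite order, and it is constant on the connected space $Z^\circ$. It is trivial at the classical points of Lemma \ref{lem:dense}, hence everywhere.

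(2) By local-global compatibility \cite{Ca}, the component at $p$ of the automorphic representation is an irreducible unramified principal series. Every refinement occurs in its Jacquet module, and so gives a point of $Y(U^p,\overline\rho)$. Conversely, by \cite[Thm.~6.3.13]{KPX}, every point over $\rho$ differs from one of these by an algebraic character. We conclude by applying (1) to each refinement.
\end{proof}

\end{document}
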